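# The cut-covering lemma is quadratic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cut-covering lemma of Kratsch and Wahlström says that a digraph with $k$ terminals has $O(k^3)$ vertices that contain a minimum vertex cut between every two sets of terminals. The known lower bound is $\Omega(k^2)$. We close the gap: $k^2$ vertices suffice, they contain all closest minimum cuts, and they can be found in deterministic polynomial time. The proof can be read as replacing a gammoid by a valuated gammoid, in the sense of Fink and Olarte, and counting coloops of an initial matroid. The method also improves the bounds for multiway cut covering, connectivity-$c$ mimicking networks and kernels for Odd Cycle Transversal.

## 1. Introduction

Let $D=(V,E)$ be a digraph. An *$(A,B)$-cut* is a set of vertices meeting every directed path from $A$ to $B$. Paths may have length zero, and a cut may meet $A\cup B$. Write $\lambda(A,B)$ for the minimum size of such a cut. A set $X$ is *closest to $A$* if it is the only minimum $(A,X)$-cut. Every pair $(A,B)$ has a minimum cut closest to $A$.

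Given terminal sets $S,T\subseteq V$ of size at most $k$, the cut-covering problem asks for a small set containing a minimum $(A,B)$-cut for all $A\subseteq S$ and $B\subseteq T$.

### Previous results

Kratsch and Wahlström [KW20] proved in 2012 that $O(k^3)$ vertices suffice, and found them in randomized polynomial time. They also showed that $\Omega(k^2)$ can be necessary.

He, Li and Wahlström [HLW] obtained $O(k^2)$ for acyclic digraphs. Their paper contains $\Omega(k^2)$ lower bounds for every graph with the same terminal cut values, both for directed vertex cuts and for undirected edge cuts.

Koana and Kumabe [KK] recently made the cubic construction deterministic. For general digraphs, and even for undirected edge cuts, the best upper bound has remained cubic; see [ESW, Table 1].

### New results

**Theorem 1.** Let $D$ be a digraph, let $S,T\subseteq V$ be nonempty and possibly overlapping, and let $r=\lambda(S,T)$. In deterministic polynomial time one can compute $Z\subseteq V\setminus(S\cup T)$ with
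$$|Z|\le \min\{(|S|-1)|T|,\ r(|S|+|T|-r)\}$$
such that, for all $A\subseteq S$ and $B\subseteq T$, every minimum $(A,B)$-cut closest to $A$ lies in $S\cup T\cup Z$. The bound $(|S|-1)|T|$ is sharp for all values of $|S|$ and $|T|$.

**Corollary 2.**

1. For every digraph with $k$ terminals there is a digraph with at most $k^2$ vertices and $k^3$ arcs that has the same value $\lambda(A,B)$ for all sets $A,B$ of terminals. The same holds for undirected graphs.
2. An undirected multigraph in which $m$ edges meet the terminals can be contracted to at most $m^2$ edges, preserving the minimum edge-cut value between every two disjoint sets of terminals.
3. A gammoid of rank $r\ge1$ on $m$ elements is a restriction of a strict gammoid on at most $r(m-r+1)$ elements.

The constructions in (1) and (2) take deterministic polynomial time.

By the lower bounds above, the vertex bound in (1) and the edge bound in (2) are optimal up to constant factors.

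For subsets $T_1,\dots,T_s$ of the terminals of an undirected graph, a *multiway cut* is a vertex set that is a $(T_i,T_j)$-cut for all $i\ne j$.

**Theorem 3.** Fix $s\ge2$. Given an undirected graph with $k$ terminals, one can compute in deterministic polynomial time a set of at most $k^s$ vertices that contains a minimum multiway cut for every choice of $T_1,\dots,T_s$.

The previous bound was $O(k^{s+1})$ [KW20, KK].

A *connectivity-$c$ mimicking network* of an undirected multigraph preserves all minimum edge-cut values between disjoint terminal sets, truncated at $c$.

**Theorem 4.** Every multigraph with $k$ terminals has a connectivity-$c$ mimicking network with $O(kc^2)$ edges.

Chalermsook et al. [C+] proved the existence bound $O(kc^4)$. Liu [L] proved $O(kc^3)$ and suggested that $O(kc^2)$, or even $O(kc)$, should hold. Theorem 4 is also an existence statement.

**Theorem 5.** Odd Cycle Transversal, with solution size $k$, has a deterministic kernel with $O(k^3\log^3k)$ vertices and edges.

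The deterministic kernel of [KK] has $O(k^{12})$ vertices and edges, and the randomized compression of [KW14] has $\tilde O(k^{4.5})$ bits. Part of our gain comes from elementary steps which, with the cubic lemma, would give $\tilde O(k^4)$.

### The method

Fink and Olarte [FO] treat transversal matroids and strict gammoids as special cases of valuated ones. They study a valuated presentation by *zooming*: keep only the entries of least valuation in each row, and read off an initial matroid. One step of our proof can be described in these terms.

Give every arc length $1$. The resulting valuated strict gammoid [FO, §7] is realized over $\mathbb Q(\varepsilon)$ by the equations
$$g(u)=\varepsilon\sum_{u\to w}c_{uw}\,g(w)\qquad(u\notin T)$$
with generic coefficients. Zooming at the origin leaves only the left-hand sides. So if $g$ is integral on a cut and satisfies these equations on the source side of the cut, then it vanishes there modulo $\varepsilon$, whether or not $D$ has cycles. One valuation serves all cuts simultaneously.

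For a vertex $v$ of a closest cut, we multiply such a $g$ by a second function that vanishes on the sink side. The product reduces modulo $\varepsilon$ to the indicator of $v$. All these products lie in one space of dimension at most $|S||T|$. Hence every such $v$ is a coloop of a single initial matroid of rank at most $|S||T|$.

The second function encodes the sink-only copies of [KW20]. The use of two factors instead of three comes from [HLW], where a topological order does the job of our valuation. For the deterministic algorithm we replace generic scalars by explicit matrices, following [CGGRT, KS, KK].

## 2. Preliminaries

Put $n=|V|$ and discard loops. Let $N^-[u]$ consist of $u$ and its in-neighbours, and $N^+[u]$ of $u$ and its out-neighbours. For sets, take unions. Undirected graphs are treated as symmetric digraphs. A *separation* is a pair $(L,X)$ of disjoint vertex sets with $N^+[L]\subseteq L\cup X$.

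### 2.1 Closest cuts

The *source side* of an $(A,B)$-cut $X$ is the set $L$ of vertices reachable from $A\setminus X$ in $D-X$. Then $(L,X)$ is a separation, $A\subseteq L\cup X$, and $B\cap L=\emptyset$. If $X$ is minimum, then $X=(A\cup N^+[L])\setminus L$, because the right-hand side is a cut contained in $X$.

A minimum $(A,B)$-cut $X$ with inclusion-minimal source side is closest to $A$. Indeed, an $(A,X)$-cut of size at most $|X|$ is a minimum $(A,B)$-cut whose source side is contained in that of $X$, so it equals $X$.

**Lemma 6.** Let $X$ be a minimum $(A,B)$-cut closest to $A$, with source side $L$.

(a) Every $J\subseteq(L\cup X)\setminus A$ satisfies $|N^-[J]\cap L|\ge|J|$, with strict inequality if $J$ meets $X$.

(b) There is an injection $\tau:V\setminus B\to V\setminus X$ with $\tau(u)\in N^+[u]$ for all $u$.

*Proof.* (a) Put $X'=(X\cup(N^-[J]\cap L))\setminus J$. Then
$$|X'|=|X|+|N^-[J]\cap L|-|J|.$$
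Take a path from $A$ to $X$, stopped at its first vertex in $X$. Its other vertices lie in $L$. It starts outside $J$, and its last vertex outside $J$ belongs to $X'$. So $X'$ is an $(A,X)$-cut. Hence $|X'|\ge|X|$, with equality only if $X'=X$. If $J$ meets $X$, then $X'\neq X$.

(b) Menger's theorem gives disjoint paths to $B$, one starting at each vertex of $X$. For $u\notin B$, let $\tau(u)$ be the successor of $u$ if $u$ lies on one of these paths, and $u$ otherwise. ∎

### 2.2 Initial spaces

Let $K=\mathbb Q(\varepsilon)$, with valuation the order of vanishing at $\varepsilon=0$. Let $\mathcal O$ be the ring of elements of nonnegative valuation. For $h\in\mathcal O^I$, write $\bar h\in\mathbb Q^I$ for its value at $\varepsilon=0$. The *initial space* of a subspace $\Lambda\subseteq K^I$ is
$$\operatorname{in}\Lambda=\{\bar h:h\in\Lambda\cap\mathcal O^I\}.$$
It realizes the initial matroid, at the origin, of the valuated matroid of $\Lambda$. The next fact is standard.

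**Lemma 7.** We have $\dim_{\mathbb Q}\operatorname{in}\Lambda=\dim_K\Lambda$. A basis of $\operatorname{in}\Lambda$ can be computed in polynomial time from a spanning set of $\Lambda$.

*Proof.* Write a basis of $\Lambda$ as the rows of a matrix. For each row in turn, divide it by one of its entries of least valuation, and clear that column in all other rows. Rows already processed remain in $\mathcal O^I$.

The final matrix has entries in $\mathcal O$ and contains an identity submatrix. Its rows are therefore an $\mathcal O$-basis of $\Lambda\cap\mathcal O^I$, and their reductions are a basis of $\operatorname{in}\Lambda$. Every intermediate entry is a quotient of minors of the starting matrix, so degrees and bit lengths stay polynomial. ∎

### 2.3 Coefficients

Let $V'=\{u':u\in V\}$ be a disjoint copy of $V$. A *$(d,\kappa)$-system* is a family of invertible rational $d\times d$ matrices $C_{iw}$, for $i\in V\cup V'$ and $w\in V$, with the following property.

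> Let $I\subseteq V\cup V'$, $W\subseteq V$ and $c_{iw}\in\{0,1,\varepsilon\}$. If some injection $\sigma:I\to W$ has $c_{i\sigma(i)}\ne0$ for all $i$, then the image of the block matrix $(c_{iw}C_{iw})_{i\in I,w\in W}$ has codimension at most $\kappa$.

A $(1,0)$-system exists. Indeed, each of the finitely many conditions follows from the nonvanishing of a determinant that is a nonzero polynomial in the scalars $C_{iw}$. *A reader interested only in the size bounds can take $d=1$ and $\kappa=0$ throughout.*

The algorithms need an explicit system. The following is a variant of the Wronskian constructions in [GK, KS, KK].

**Lemma 8.** A $(d,2n^2)$-system can be constructed in time polynomial in $n$ and $d$.

*Proof.* Choose distinct numbers $\alpha_i$ ($i\in V\cup V'$) and $\beta_w$ ($w\in V$) from $\{1,\dots,3n\}$. Let $C_{iw}$ send $y\in\mathbb Q^d$ to the first $d$ Taylor coefficients at $z=\alpha_i$ of
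$$\sum_{j=1}^d y_j(z-\beta_w)^{-j}.$$
This function is a polynomial of degree less than $d$ divided by $(z-\beta_w)^d$. It cannot vanish to order $d$ at $\alpha_i$ unless it is zero. So $C_{iw}$ is invertible.

Take $I,W,c,\sigma$ as in the definition and put $\nu=|I|\le n$. We may assume $W=\sigma(I)$. If $d\le2\nu$, the codimension is at most $d\nu\le2n^2$, so assume $d>2\nu$.

Identify an input of the block matrix with a tuple $(\varphi_w)_{w\in W}$ of functions of the displayed form, now with coefficients in $K$. We show that the matrix is injective on tuples whose pole orders are at most $d-2\nu$. Its rank is then at least $\nu(d-2\nu)$, as required.

Suppose such a tuple lies in the kernel and has $h\ge1$ nonzero members. They have distinct poles, so they are linearly independent over $K$. Since the characteristic is zero, their Wronskian $\Omega\in K(z)$ is nonzero. It is regular at infinity. Its poles lie among the $h$ corresponding points $\beta_w$, and each has order at most $d-2\nu+h-1$.

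For each of the $h$ indices $i$ with $\varphi_{\sigma(i)}\neq0$, the nontrivial combination $\sum_w c_{iw}\varphi_w$ vanishes to order at least $d$ at $\alpha_i$. Substituting it for $\varphi_{\sigma(i)}$ multiplies $\Omega$ by a nonzero element of $K$. So $\Omega$ vanishes to order at least $d-h+1$ at $\alpha_i$. Comparing zeros and poles gives
$$h(d-h+1)\le h(d-2\nu+h-1).$$
Thus $h\ge\nu+1$, a contradiction. ∎

## 3. Proof of Theorem 1

Fix a $(d,\kappa)$-system with $\kappa<d$. For $f:V\to\mathbb Q^d$ and $g:V\to K^d$, define
$$\Delta f(u)=\sum_{w\in N^-[u]}C_{uw}f(w),\qquad \Delta' f(u)=\sum_{w\in N^-[u]}C_{u'w}f(w),$$
$$\Gamma g(u)=C_{uu}g(u)+\varepsilon\sum_{u\to w}C_{uw}g(w).$$
Let
$$\mathcal A=\{f:\Delta f=0\text{ on }V\setminus S\},\qquad \mathcal B=\{g:\Gamma g=0\text{ on }V\setminus T\}.$$
Applying the defining property of the system with $\sigma(u)=u$ gives
$$\dim_{\mathbb Q}\mathcal A\le d|S|+\kappa,\qquad \dim_K\mathcal B\le d|T|+\kappa.\tag{1}$$

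### 3.1 Functions attached to a separation

**Lemma 9.** Let $(L,X)$ be a separation and let $v\in V$. Suppose there is an injection
$$\sigma:((L\cup X)\setminus S)\cup\{v'\}\to L$$
with $\sigma(u)\in N^-[u]$ for all $u\in(L\cup X)\setminus S$ and $\sigma(v')\in N^-[v]$. Then there is a subspace $P\subseteq\mathbb Q^d$ of codimension at most $\kappa$ such that, for each $p\in P$, some $f\in\mathcal A$ satisfies
$$\Delta'f(v)=p,\qquad \Delta'f=0\text{ outside }L\cup X.$$
Such an injection exists if $v\in X\setminus S$ and
$$|N^-[J]\cap L|\ge|J|\quad\text{for all }J\subseteq(L\cup X)\setminus S,\text{ strictly when }v\in J.\tag{2}$$

*Proof.* If $f$ is supported on $L$, then $\Delta f$ and $\Delta'f$ vanish outside $L\cup X$. On these functions consider the map
$$f\mapsto\big(\Delta f|_{(L\cup X)\setminus S},\ \Delta'f(v)\big).$$
The injection $\sigma$ shows that its image has codimension at most $\kappa$. Let $P$ consist of those $p$ for which $(0,p)$ is in the image. The last assertion is Hall's theorem. ∎

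The next lemma is the zooming step.

**Lemma 10.** Let $(L,X)$ be a separation and let $v\in X$. Suppose there is an injection
$$\tau:V\setminus(T\setminus L)\to V\setminus X$$
with $\tau(u)\in N^+[u]$ for all $u$. Then there is a subspace $Q\subseteq\mathbb Q^d$ of codimension at most $\kappa$ such that, for each $q\in Q$, some $g\in\mathcal B$ takes values in $\mathcal O^d$ on $L\cup X$ and satisfies
$$\overline{g(v)}=q,\qquad \overline{g(u)}=0\quad\text{for }u\in(L\cup X)\setminus\{v\}.$$

*Proof.* For $y\in K^d$, prescribe $g(v)=y$ and $g=0$ on $X\setminus\{v\}$. Consider the equations $\Gamma g=0$ on $V\setminus(T\setminus L)$, with unknowns $g|_{V\setminus X}$. The injection $\tau$ shows that they are solvable for all $y$ in a subspace $\tilde Q\subseteq K^d$ of codimension at most $\kappa$. Put $Q=\operatorname{in}\tilde Q$. It has the same codimension, by Lemma 7.

Given $q\in Q$, choose $y\in\tilde Q\cap\mathcal O^d$ with $\bar y=q$, and a corresponding solution $g$. Then $g\in\mathcal B$, and
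$$g(u)=-\varepsilon\,C_{uu}^{-1}\sum_{u\to w}C_{uw}g(w)\qquad(u\in L).\tag{3}$$
Every $w$ in this sum lies in $L\cup X$. If $g$ is nonzero on $L$, let $a$ be the least valuation of an entry of $g|_L$. Equation (3) gives $a\ge1+\min(a,0)$, which forces $a\ge1$. ∎

### 3.2 Counting

Remove from $T$ all vertices not reachable from $S$. This changes no family of $(A,B)$-cuts and does not increase the claimed bound. If $T$ becomes empty, take $Z=\emptyset$.

Use Lemma 8 with $d=14n^4$ and $\kappa=2n^2$, so that $\theta=\kappa/d\le1/(7n^2)$. Define
$$(f*g)(u)=\Delta'f(u)\otimes g(u)\in K^{d^2},\qquad \Lambda=\operatorname{span}_K\{f*g:f\in\mathcal A,\ g\in\mathcal B\}.$$
Let $\mu(v)$ be the dimension of the space of members of $\operatorname{in}\Lambda$ that vanish at all vertices other than $v$. Put
$$Z_0=\{v:\mu(v)\ge(d-\kappa)^2\}.$$
By Lemma 7, this set is computable in polynomial time. The subspaces defining the numbers $\mu(v)$ have disjoint supports, so
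$$|Z_0|(d-\kappa)^2\le\dim\operatorname{in}\Lambda=\dim\Lambda.\tag{4}$$

**Closest cuts lie in $S\cup Z_0$.** Let $X$ be a minimum $(A,B)$-cut closest to $A$, let $L$ be its source side, and let $v\in X\setminus S$. Lemma 6(a) gives (2). Since $B\subseteq T\setminus L$, Lemma 6(b) gives the hypothesis of Lemma 10.

For $p\in P$ and $q\in Q$, take $f$ and $g$ from Lemmas 9 and 10. The product $f*g$ is exactly zero outside $L\cup X$, and its entries on $L\cup X$ lie in $\mathcal O$. Its reduction is $p\otimes q$ at $v$ and zero elsewhere. Thus $\mu(v)\ge\dim(P\otimes Q)\ge(d-\kappa)^2$.

**The set $T$ lies in $Z_0$.** For $v\in T$, choose a path from $S$ to $v$ with only its first vertex in $S$. Apply Lemma 9 to the separation $(V,\emptyset)$. The injection sends $v'$ to $v$, each vertex of the path except the first to its predecessor, and every other vertex of $V\setminus S$ to itself. Apply Lemma 10 to $(V\setminus T,T)$, with $\tau$ the identity. The same product argument gives $v\in Z_0$.

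**The size of $Z_0$.** Let $Y$ be a minimum $(S,T)$-cut with source side $L_0$, and put $R=V\setminus(L_0\cup Y)$. Then $S\subseteq L_0\cup Y$ and $T\subseteq R\cup Y$.

For a function supported on $L_0$, membership in $\mathcal A$ imposes $d(|L_0|+r-|S|)$ equations. These members of $\mathcal A$ therefore form a space of dimension at least $d(|S|-r)$. If $g$ is supported on $R$, then $\Gamma g$ vanishes on $L_0$. So in the same way, the members of $\mathcal B$ supported on $R$ form a space of dimension at least $d(|T|-r)$.

The product $*$ vanishes on this pair of spaces. By (1),
$$\dim\Lambda\le(d|S|+\kappa)(d|T|+\kappa)-d^2(|S|-r)(|T|-r).$$
Put $\rho=r(|S|+|T|-r)\le|S||T|$. Since $2\theta(\rho+1+n)\le6n^2\theta<1$, inequality (4) gives
$$|Z_0|\le\frac{\rho+2n\theta+\theta^2}{(1-\theta)^2}<\rho+1.$$
Let $Z$ be $Z_0$ with all the original terminals removed. Then $|Z|\le\rho-|T|$, which gives both upper bounds.

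**Sharpness.** The case $|S|=1$ is trivial. Let $S=\{s_1,\dots,s_p\}$ with $p\ge2$. For each $t\in T$, create a path $s_1\to x_{2,t}\to\dots\to x_{p,t}\to t$, and add the arcs $s_i\to x_{i,t}$ for $2\le i\le p$. For $A=\{s_1,\dots,s_i\}$, the set $\{x_{i,t}\}$ is a minimum $(A,\{t\})$-cut closest to $A$. So all $(p-1)|T|$ new vertices must lie in $Z$. ∎

## 4. Proof of Corollary 2

Recall that the *strict gammoid* of a digraph with sources $S$ is the matroid on its vertices in which $I$ is independent when $\lambda(S,I)=|I|$. Its rank function is $\lambda(S,\cdot)$. A *gammoid* is a restriction of a strict gammoid.

**Lemma 11.** In polynomial time one can delete arcs of $D$ so that every in-degree is at most $|S|$ and no value $\lambda(A,B)$ with $A\subseteq S$ changes.

*Proof.* Process the vertices $w$ one at a time. In the strict gammoid of $D-w$ with sources $S\setminus\{w\}$, choose a basis $W$ of the set of in-neighbours of $w$. Delete the arcs into $w$ from outside $W$, obtaining $D'$.

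Let $X$ be a minimum $(A,B)$-cut of $D'$ closest to $A$, with source side $L$. Suppose it is not a cut of $D$. Then some deleted arc $uw$ has $u\in L$ and $w\notin L\cup X$. In particular $W\cap L=\emptyset$.

Put $Y=(X\cup(S\setminus L))\setminus\{w\}$. In $D-w=D'-w$, every path from a source to a vertex outside $L$ meets $Y$. So $W\cup Y$ has rank at most $|Y|$.

Since $X$ is closest to $A$ and does not separate $u$ from $A$, every $(A,X\cup\{u\})$-cut of $D'$ has more than $|X|$ vertices. Hence $D'$ has $|X|+1$ disjoint paths from $A$ to $X\cup\{u\}$, and they lie in $L\cup X$. Adding trivial paths at $Y\setminus X$ shows that $Y\cup\{u\}$ is independent. Thus $W\cup Y$ does not span $u$, contradicting the choice of $W$. ∎

For $U\subseteq V$, the *torso* on $U$ has an arc $uw$ whenever $D$ has a path from $u$ to $w$ with no internal vertex in $U$. For $A,B,X\subseteq U$, the set $X$ is an $(A,B)$-cut in the torso exactly when it is one in $D$. So the torso on $S\cup T\cup Z$ preserves $\lambda(A,B)$ for all $A\subseteq S$ and $B\subseteq T$.

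**(1)** Take $S=T$ to be the terminal set. The torso has at most $k+(k-1)k=k^2$ vertices. Apply Lemma 11. If $D$ is symmetric, so is its torso, and we keep each edge for which at least one orientation survives. This graph lies between two digraphs with the same cut values, so it has those values too.

**(2)** Apply Theorem 1 to the line graph, with $S=T$ the set of edges that meet terminals. Edge cuts between $A$ and $B$ are exactly the cuts in the line graph between the edges meeting $A$ and the edges meeting $B$. We obtain at most $m^2$ edges containing a minimum cut for every pair. Contract all other edges. This preserves those cuts and decreases no cut value.

**(3)** Let $F$ be the ground set. Adding $r$ new sources, each joined to all old sources, presents the gammoid as a restriction of a strict gammoid of rank $r$. Any basis of a strict gammoid is the source set of some presentation of it [IP; see also FO, §7]. So we may assume that the source set $S$ is a basis contained in $F$. We may also delete all arcs entering $S$.

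Now $I\subseteq F$ is independent exactly when $\lambda(S\setminus I,I\setminus S)=|I\setminus S|$. The case $F=S$ is trivial. Otherwise apply Theorem 1 with $T=F\setminus S$. The torso has no arcs entering $S$, so it presents the same gammoid. It has at most $m+(r-1)(m-r)=r(m-r+1)$ vertices. ∎

## 5. Proof of Theorem 3

Take $S=T$ to be the terminal set, and write $N[\cdot]$ for closed neighbourhoods. Use Lemma 8 with $\theta=\kappa/d=1/(7sk^s)$. Let $\Lambda$ be spanned by the functions
$$u\mapsto\Delta'f_2(u)\otimes\dots\otimes\Delta'f_s(u)\otimes g(u)\qquad(f_i\in\mathcal A,\ g\in\mathcal B).$$
Define $\mu$ as before and put $Z_0=\{v:\mu(v)\ge(d-\kappa)^s\}$. By (1) and Lemma 7,
$$|Z_0|\le\Big(\frac{k+\theta}{1-\theta}\Big)^s\le k^s(1+3\theta)^s\le k^s(1+6s\theta)<k^s+1.$$
The argument of §3.2 shows that $T\subseteq Z_0$.

Suppose that $v\notin T$ lies in every minimum multiway cut for some $T_1,\dots,T_s$. We claim that $v\in Z_0$. Fix one such cut $X$. Partition $V\setminus X$ into sets $V_1,\dots,V_s$, possibly empty, with no edges between them and with $T_i\subseteq V_i\cup X$. Put $L_i=V\setminus(X\cup V_i)$.

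For $J\subseteq(L_i\cup X)\setminus T$, replace $V_i$ by $V_i\cup J$ and every other $V_j$ by $V_j\setminus N[J]$. This exhibits
$$(X\cup(N[J]\cap L_i))\setminus J$$
as a multiway cut of size $|X|+|N[J]\cap L_i|-|J|$. It avoids $v$ if $v\in J$. So each separation $(L_i,X)$ satisfies (2).

For $i\ge2$, Lemma 9 supplies functions $f_i$ with $\Delta'f_i=0$ on $V_i$. For $i=1$, Hall's theorem matches $(L_1\cup X)\setminus T$ into $L_1$. Extending this matching by the identity on $V_1$ verifies the hypothesis of Lemma 10 for $(V_1,X)$.

The resulting products vanish on $V_2\cup\dots\cup V_s$, and they reduce to zero on $(V_1\cup X)\setminus\{v\}$. Their reductions at $v$ span a tensor product of $s$ spaces of dimension at least $d-\kappa$. This proves the claim.

We finish as in [KW20]. If some vertex $u$ lies outside $Z_0$, delete it and make its neighbourhood a clique. The multiway cuts of the new graph are exactly the old ones avoiding $u$. By the claim, these include a minimum one for every tuple. Recompute $Z_0$ and repeat. The process ends with at most $k^s$ vertices. ∎

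## 6. Proof of Theorem 4

We need a version of Theorem 1 for unbalanced cuts.

**Lemma 12.** Let $S=T$, and let $a$ be a positive integer. Consider all minimum $(A,B)$-cuts $X$ closest to $A$ with $A\cup B=T$ and $|A\cup X|\le a$. Together they contain at most $a|T|$ vertices outside $T$.

*Proof.* Use a $(1,0)$-system. Let $X$ be such a cut, with source side $L$. Then $T\cap L\subseteq A$.

If $g\in\mathcal B$ vanishes on $A\cup X$, it vanishes on $L$. Otherwise a value of least valuation on $L\setminus T$ would contradict the equation $\Gamma g=0$ at its vertex. So the restriction of $\mathcal B$ to $L\cup X$ has dimension at most $a$.

There are finitely many cuts and $K$ is infinite. Hence a generic subspace $\mathcal B'\subseteq\mathcal B$ of dimension $\min(a,\dim\mathcal B)$ surjects onto all these restrictions simultaneously.

The product constructed in §3.2 for $v\in X\setminus T$ depends on $g$ only through $g|_{L\cup X}$, so we may take $g\in\mathcal B'$. The span of $\mathcal A*\mathcal B'$ has dimension at most $a|T|$, and its initial space contains the indicator of every such $v$. ∎

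We combine this with the decomposition used by Liu [L], building on [C+]. Let $G$ be a multigraph in which $m$ edges meet the terminals. We will find a set $F$ of $O(mc)$ edges containing a minimum cut for every pair of disjoint terminal sets whose cut value is at most $c$.

This proves the theorem. Attaching a new terminal to each old one by $c$ parallel edges preserves the truncated cut values and makes $m=kc$. We then contract all edges outside $F$.

**Decomposition.** Start with one piece consisting of all nonterminals. Write $\partial U$ for the set of edges with exactly one end in a piece $U$. Split $U$ into two pieces whenever they are joined by at most $c$ edges and each meets at least $3c$ edges of $\partial U$. Continue until no split is possible.

A split does not increase $\sum_U(|\partial U|-2c)$. After the first split, every piece satisfies $|\partial U|\ge3c$, and hence $|\partial U|\le3(|\partial U|-2c)$. So the final pieces satisfy $\sum_U|\partial U|\le3m$.

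**One piece.** Let $E_U$ be the set of edges meeting $U$. Let $D_U$ be the graph on $E_U$ in which two edges are adjacent if they share an end in $U$. Its terminal set is $\partial U$.

Suppose $A\cup B=\partial U$, and let $X$ be an $(A,B)$-cut of $D_U$ of size at most $c$. Let $U_1$ consist of the vertices of $U$ that meet an edge on its source side. All edges between $U_1$ and $U\setminus U_1$ lie in $X$. The edges of $A\setminus X$ meet $U_1$, and those of $B\setminus X$ meet $U\setminus U_1$. Since $U$ cannot be split, $\min(|A|,|B|)<4c$.

Take the minimum cut closest to the smaller of $A$ and $B$. Lemma 12, with $a=5c$, gives a set $F_U$ of at most $(5c+1)|\partial U|$ edges that contains a minimum cut for every such pair. Let $F$ be the union of the sets $F_U$ and the edges meeting terminals. Then $|F|=O(mc)$.

**Gluing.** Let $C$ be a minimum edge cut between terminal sets $A_0$ and $B_0$, with $|C|\le c$. Fix a piece $U$. Put the edges of $C\cap\partial U$ in both $A$ and $B$. Put each other edge of $\partial U$ in $A$ if it is reachable from $A_0$ in $G-C$, and in $B$ otherwise.

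Then $C\cap E_U$ is an $(A,B)$-cut in $D_U$. Replace it by a minimum such cut $X\subseteq F_U$. Note that $X\supseteq A\cap B=C\cap\partial U$.

The set $(C\setminus E_U)\cup X$ still separates $A_0$ from $B_0$. A path avoiding it could use edges of $C$ only inside $U$. On some visit to $U$ it would therefore enter through $A$ and leave through $B$, contradicting the choice of $X$. Performing this replacement for each piece gives a minimum cut contained in $F$. ∎

## 7. Proof of Theorem 5

An *odd cycle transversal* of $G$ is a vertex set whose deletion leaves a bipartite graph. Let $\operatorname{oct}(G)$ be the minimum size of one.

**Lemma 13.** Given $G$ and an odd cycle transversal $U$ of size $m\ge1$, one can compute in deterministic polynomial time a graph $G'$ with $O(m^3)$ vertices and edges and with $\operatorname{oct}(G')=\operatorname{oct}(G)$.

*Proof.* We use the auxiliary graph of Reed, Smith and Vetta [RSV]. Let $P_0,P_1$ be the sides of $G-U$. Form $G^*$ from $G-U$ by adding terminals $u_0,u_1$ for each $u\in U$, and joining $u_i$ to the neighbours of $u$ in $P_{1-i}$. This graph is bipartite, with $u_i$ on side $i$.

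Let $U_0\subseteq U$, and let $\chi:U\setminus U_0\to\{0,1\}$ be a proper colouring of $G[U\setminus U_0]$. Put both copies of each vertex of $U_0$ in both $A$ and $B$. For $u\in U\setminus U_0$, put $u_{\chi(u)}$ in $A$ and $u_{1-\chi(u)}$ in $B$. We claim that
$$\operatorname{oct}(G)=\min_{U_0,\chi}\big(\lambda_{G^*}(A,B)-|U_0|\big).\tag{5}$$

For one inequality, take a transversal $Y$ and a proper 2-colouring $\chi$ of $G-Y$, and put $U_0=Y\cap U$. Delete from $G^*$ the $|Y|+|U_0|$ vertices corresponding to $Y$. On each remaining component, colour and side agree everywhere or nowhere. So the deleted set is an $(A,B)$-cut.

Conversely, an $(A,B)$-cut $X$ contains both copies of each vertex of $U_0$. Its image $Y$ in $G$ thus has size at most $|X|-|U_0|$. Colour $U\setminus Y$ by $\chi$. Colour every other vertex of $G-Y$ by its side if it is reachable from $A$ in $G^*-X$, and by the opposite side otherwise. This colouring is proper, which proves (5).

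Apply Corollary 2(1) to $G^*$, obtaining an undirected graph with $O(m^3)$ vertices and edges. Put $u_i$ on side $i$ and all nonterminals on side $0$. Replace each edge by a path of length $4$ if its ends are on the same side, and of length $3$ otherwise. The resulting bipartite graph $H$ has the same terminal cut values as $G^*$.

Obtain $G'$ from $H$ by identifying $u_0$ with $u_1$ for each $u\in U$ and adding the edges of $G[U]$. Then $(G')^*=H$ and $G'[U]=G[U]$. Formula (5) gives $\operatorname{oct}(G')=\operatorname{oct}(G)$. ∎

We use two known algorithms. Whether $\operatorname{oct}(G)\le k$ can be decided in time $2^{O(k)}n^{O(1)}$ [RSV]. A transversal of size $O(\operatorname{oct}(G)\log n)$ can be found in deterministic polynomial time [GVY].

If $k\le\log_2n$, solve the instance exactly in polynomial time. Otherwise the approximation algorithm either proves $\operatorname{oct}(G)>k$ or returns a transversal of size $O(k^2)$. Lemma 13 then gives an equivalent instance with $O(k^6)$ vertices and the same $k$.

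Run the approximation algorithm on this smaller instance. It either rejects or returns a transversal of size $O(k\log k)$. A second application of Lemma 13 gives $O(k^3\log^3k)$ vertices and edges. ∎

## References

- **[C+]** P. Chalermsook, S. Das, Y. Kook, B. Laekhanukit, Y. P. Liu, R. Peng, M. Sellke, D. Vaz. Vertex sparsification for edge connectivity. SODA 2021; arXiv:2007.07862.
- **[CGGRT]** A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, T. Thierauf. Bipartite matching is in NC. Preprint, 2026.
- **[ESW]** E. Eiben, R. Sharma, M. Wahlström. Quasi-polynomial-sized vertex multicut-mimicking networks and kernelization for Vertex Multiway Cut. arXiv:2611.07880.
- **[FO]** A. Fink, J. A. Olarte. Presentations of transversal valuated matroids. arXiv:1903.08288.
- **[GK]** V. Guruswami, S. Kopparty. Explicit subspace designs. *Combinatorica* 36 (2016).
- **[GVY]** N. Garg, V. V. Vazirani, M. Yannakakis. Multiway cuts in directed and node weighted graphs, ICALP 1994; and Approximate max-flow min-(multi)cut theorems and their applications, *SIAM J. Comput.* 25 (1996).
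- **[HLW]** Z. He, J. Li, M. Wahlström. Near-linear-time, optimal vertex cut sparsifiers in directed acyclic graphs. ESA 2021; arXiv:2011.13485.
- **[IP]** A. W. Ingleton, M. J. Piff. Gammoids and transversal matroids. *J. Combin. Theory Ser. B* 15 (1973).
- **[KK]** T. Koana, S. Kumabe. A deterministic polynomial kernel for Odd Cycle Transversal. arXiv:2609.29141.
- **[KS]** S. Kopparty, S. Saraf. On the CGGRT criterion for detecting bipartite perfect matchings in NC. arXiv:2607.15554.
- **[KW14]** S. Kratsch, M. Wahlström. Compression via matroids: a randomized polynomial kernel for Odd Cycle Transversal. *ACM Trans. Algorithms* 10 (2014).
- **[KW20]** S. Kratsch, M. Wahlström. Representative sets and irrelevant vertices: new tools for kernelization. *J. ACM* 67 (2020); FOCS 2012.
- **[L]** Y. P. Liu. Vertex sparsification for edge connectivity in polynomial time. ITCS 2023; arXiv:2011.15101.
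- **[RSV]** B. Reed, K. Smith, A. Vetta. Finding odd cycle transversals. *Oper. Res. Lett.* 32 (2004).
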